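\documentclass[a4paper,reqno]{amsproc}
\usepackage{amsmath,amssymb}
\theoremstyle{plain}
\newtheorem{definition}{Definition}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{theorem}{Theorem}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\D}{\mathbb D}
\newcommand{\cU}{\mathcal U}
\newcommand{\cK}{\mathcal K}
\newcommand{\cH}{\mathcal H}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cE}{\mathcal E}
\newcommand{\cN}{\mathcal N}
\newcommand{\cY}{\mathcal Y}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\MA}{MA}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\Per}{Per}
\DeclareMathOperator{\Capa}{Cap}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}
\title{Large Deviations for Hermitian Matrix Pencils}
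\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 60B20, 15A22; Secondary 60F10, 32W20, 46L54}
\keywords{Spectral curve, two-matrix model, free entropy, Monge--Amp\`ere measure, BMV polynomials}

\begin{abstract}
We determine, to leading exponential order, the volume of the set of pairs of $n\times n$ Hermitian matrices whose spectral curve $\det(\lambda I-A-tB)=0$ has a prescribed limit. The exponent is explicit. It consists of the entropy of a complex Monge--Amp\`ere measure and three logarithmic energies. It follows that the spectra of any number of linear combinations of two independent GUE matrices satisfy a joint large deviation principle at speed $n^2$. It also follows that, under a norm cutoff, the free energy converges for every two-matrix model whose potential is a linear combination of the BMV polynomials. No convexity or smallness is assumed.
\end{abstract}
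\maketitle

\section{Introduction}

\subsection{The Problem}
Let $A$ and $B$ be Hermitian $n\times n$ matrices. Stahl \cite{St} proved the conjecture of Bessis, Moussa and Villani \cite{BMV} on $\Tr e^{A-tB}$ by working on the Riemann surface defined by the form
\[
p_{A,B}(\lambda,x,y):=\det(\lambda I-xA-yB).
\]
This form records the spectra of all members of the pencil $xA+yB$. Equivalently, it records the traces of the BMV polynomials $S_{m,k}(A,B)$, the sums of all words of length $m$ with $k$ letters $B$. Stahl's theorem and its extensions \cite{Hei,PRT} give inequalities that these data must satisfy, and the theorem of Helton and Vinnikov \cite{HV} says which forms occur.

We answer the corresponding quantitative question: \emph{how many} pairs $(A,B)$ have approximately a given spectral curve? This is the problem of computing Voiculescu's microstates free entropy \cite{Voi} when the prescribed data are those of the pencil.

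\subsection{Earlier Results}
The large deviations of the spectrum of one Gaussian matrix were found by Ben Arous and Guionnet \cite{BAG}. Two members of a pencil are covered by the asymptotics of spherical integrals \cite{GZe}. Three members lead to the randomized Horn problem. Bounds for it were given in \cite{BGH}, and Narayanan and Sheffield \cite{NS} proved matching bounds, under a nondegeneracy assumption, in terms of a surface tension of hives. We know of no such result for four or more members.

For general words in several matrices there are the upper and lower bounds of \cite{BCG}, and free energies are known to converge for convex potentials and small perturbations of Gaussian ones \cite{GMS,Jek}. A full large deviation principle at speed $n^2$ is not available, as is discussed in \cite{GHR}, where deviations at speed $n$ are treated. The preprint \cite{OAI} shows that microstates entropy need not equal its proposed non-microstates description.

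\subsection{The Entropy of a Potential}
Fix $R>0$. Let $\cK_n$ be the set of Hermitian pairs with $\|A\cos\phi+B\sin\phi\|\le R$ for all real $\phi$. Volumes of sets of matrices refer to the inner product $\Tr XY$.

We write $\xi=(\lambda,x,y)$ and use the chart $(\lambda,1,t)$ of the complex projective plane $\PP^2$. Let $\Lambda\subset\PP^2$ be the union of the lines $\lambda=ax+by$ with $a,b\in\R$ and $a^2+b^2\le R^2$. Testing on an eigenvector shows that the zeros of $p_{A,B}$ lie in $\Lambda$ if $(A,B)\in\cK_n$. A \emph{weight} is a function $\psi$ on $\C^3\setminus\{0\}$ with $\psi(c\xi)=\psi(\xi)+\log|c|$. It is \emph{symmetric} if $\psi(\bar\xi)=\psi(\xi)$.

\begin{definition}
The space $\cU=\cU(R)$ of \textbf{potentials} consists of the symmetric plurisubharmonic (psh) weights $u$ that are pluriharmonic off $\Lambda$ and satisfy $u(1,0,0)=0$. It carries the $L^1_{\rm loc}$ topology.
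\end{definition}

For a form $p$ of degree $n$ put $u_p:=\frac1n\log|p|$. Then $u_{A,B}:=u_{p_{A,B}}$ lies in $\cU$ for $(A,B)\in\cK_n$. As a function of $\lambda$, every $u\in\cU$ is the logarithmic potential of a probability measure:
\[
u(\lambda,x,y)=\int\log|\lambda-s|\,d\mu_{x,y}(s).
\]
Hence $u\le\log(|\lambda|+R|x|+R|y|)$, and $\cU$ is compact. For real $(x,y)$ the measure $\mu_{x,y}$ lives on a bounded real interval and depends continuously on $u$. If $u=u_{A,B}$, it is the eigenvalue distribution of $xA+yB$.

Let $\cE^1$ be the class of psh weights of finite energy \cite{GZ}. For $u\in\cE^1$ the Monge--Amp\`ere measure $\MA(u)=(\frac i\pi\partial\bar\partial u)^2$ is a probability measure on $\PP^2$. With $d^2$ denoting planar Lebesgue measure, put
\[
d\tau:=1_\Lambda\frac{d^2\lambda\,d^2t}{|t(1-t)|^2},\qquad
\Ent\nu:=\int\log\frac{d\nu}{d\tau}\,d\nu,
\]
where $\Ent\nu=\infty$ unless $\nu\ll\tau$. Put also $\Sigma(\mu):=\iint\log|s-s'|\,d\mu(s)\,d\mu(s')$.

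\begin{definition}
The \textbf{entropy} of $u\in\cU\cap\cE^1$ is
\begin{equation}\label{S}
S(u):=\frac{\Sigma(\mu_{1,0})+\Sigma(\mu_{0,1})+\Sigma(\mu_{1,1})}2-\frac{\Ent\MA(u)}4+1+\frac{\log(32\pi^2)}4 .
\end{equation}
For $u\in\cU\setminus\cE^1$ we put $S(u):=-\infty$.
\end{definition}

\subsection{Two Examples with Explicit Solutions}

\subsubsection{Commuting Matrices}
If $A$ and $B$ commute and their joint eigenvalues have a smooth limiting density $f$, the limiting potential is $\int\log|\lambda-ax-by|\,f(a,b)\,da\,db$. Two distinct real lines meet only in a real point. So $\MA(u)$ lives on the real plane, and $S(u)=-\infty$.

\subsubsection{Gaussian Matrices}
Let $A$ and $B$ be independent GUE matrices, with densities proportional to $\exp(-\frac n2\Tr X^2)$. By the elliptic law, for non-real $t$ the eigenvalues of $A+tB$ fill the ellipse
\begin{equation}\label{ell}
\{a+bt:\ a,b\in\R,\ (1+|t|^2)|at-b|^2\le4(\im t)^2\}.
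\end{equation}

\begin{proposition}\label{prop1}
Let $u(\cdot,1,t)$ be the logarithmic potential of the uniform distribution on \eqref{ell}. Then $u$ extends to an element of $\cU(2)$, and $S(u)=\log(2\pi e)$.
\end{proposition}

This is Voiculescu's free entropy of two free standard semicircular variables. The proposition is proved by direct calculation in Section \ref{sec7}, and so it gives an independent check of \eqref{S}.

\subsection{The Main Result}
Theorem \ref{thm1} states the consequences for random matrices. Theorem \ref{thm2} is the explicit result from which they follow.

\begin{theorem}\label{thm1}
Let $(x_1,y_1),\dots,(x_k,y_k)\in\R^2$.

(i) For every $R>0$ and all continuous functions $V_j:\R\to\R$, the limit
\begin{equation}\label{free}
\lim_{n\to\infty}\Bigl(\frac1{n^2}\log\int_{\cK_n}e^{-n\sum_j\Tr V_j(x_jA+y_jB)}\,dA\,dB+\log n\Bigr)
\end{equation}
exists.

(ii) For independent GUE matrices $A$ and $B$, without any cutoff, the $k$-tuple of eigenvalue distributions of the matrices $x_jA+y_jB$ satisfies a large deviation principle in the weak topology, with speed $n^2$ and a good rate function.
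\end{theorem}

Every real linear combination of the $S_{m,k}(A,B)$ has the form $\sum_jV_j(x_jA+y_jB)$.

\begin{theorem}\label{thm2}
For $O\subset\cU$ let
\[
S_n(O):=\frac1{n^2}\log\Vol\{(A,B)\in\cK_n:\ u_{A,B}\in O\}+\log n .
\]
Then for every $u\in\cU$, with $O$ running through the open neighborhoods of $u$,
\[
\inf_O\liminf_{n\to\infty}S_n(O)=\inf_O\limsup_{n\to\infty}S_n(O)=S(u).
\]
\end{theorem}

The limit \eqref{free} is therefore
\begin{equation}\label{var}
\max_{u\in\cU}\Bigl(S(u)-\sum_j\int V_j\,d\mu_{x_j,y_j}\Bigr).
\end{equation}
The rate function in Theorem \ref{thm1}(ii) is the lower semicontinuous envelope of
\begin{equation}\label{rate}
(\mu_1,\dots,\mu_k)\mapsto\inf_u\Bigl(\frac12\int s^2\,d(\mu_{1,0}+\mu_{0,1})-S(u)+\log2\pi\Bigr),
\end{equation}
where $u\in\bigcup_R\cU(R)$ is subject to $\mu_{x_j,y_j}=\mu_j$ for all $j$.

The variational problem has a geometric meaning. Suppose that a maximizer $u$ of \eqref{var} is smooth and strictly psh on an open set where $\im t>0$, and let $f$ be the Lebesgue density of $\MA(u)$. Symmetric variations supported in this set and its conjugate do not change the measures $\mu_{x,y}$ with real $(x,y)$. They give $\partial\bar\partial\log f\wedge\partial\bar\partial u=0$. Thus $i\partial\bar\partial u$ is a K\"ahler metric of zero scalar curvature there.

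We do not prove uniqueness of maximizers. Nor do we treat words that are not determined by the pencil, or more than two matrices.

\subsection{Outline of the Paper}
Section \ref{sec2} fixes conventions and lists the results that we quote. In Section \ref{sec3} we show that the distribution of $p_{A,B}$ is essentially a signed count of real curves through about $n^2/4$ independent non-real points. Dropping the signs gives the upper bound in Section \ref{sec4}. The lower bound, in Section \ref{sec5}, is the main difficulty. One has to construct curves through almost that many random points which come from Hermitian matrices, and to show that the signs cause little cancellation. The proofs are summed up in Section \ref{sec6}, and Proposition \ref{prop1} is proved in Section \ref{sec7}.

Several ideas have earlier sources. Proposition \ref{prop2} rests on the classical linearization of Lax flows \cite{AvM}, and the use of points of the spectral curve as coordinates comes from separation of variables \cite{Skl}. Our Pfaffian expansion is of de Bruijn's type \cite{dB}. Functionals of the form entropy plus energy, such as Mabuchi's K-energy, were obtained as rate functions of point processes by Berman \cite{Ber17}. He also conjectured there that determinants at independent points recover solutions of the Monge--Amp\`ere equation. Proposition \ref{prop3} is a statement of this kind, and its proof ends with the variational argument used for Fekete points in \cite{BBW}.

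\section{Technical Assumptions}\label{sec2}

We assume $R=1$. This is no restriction, since multiplying $A$ and $B$ by $R$ adds $2\log R$ to both $S_n$ and $S$. The letters $C,c$ denote positive constants independent of $n$. Weights and moduli of forms are regarded as functions on $\PP^2$ by evaluation on unit vectors. The Fubini--Study probability measure is $dV$, and $\PP^2_+:=\{\im t>0\}$. We use the following facts.

\smallskip
(a) \emph{Energy} (\cite{GZ}, \cite[Theorem A]{BBGZ}). The energy $E$ of psh weights is concave, has differential $\MA$, and is continuous along decreasing sequences. One has $\cE^1=\{E>-\infty\}$. For a probability measure $\nu$ put
\[
F_\nu(\psi):=E(\psi)-\int\psi\,d\nu .
\]
A weight $\psi\in\cE^1$ satisfies $\MA(\psi)=\nu$ if and only if it maximizes $F_\nu$, and it is then unique up to a constant. Weights in $\cE^1$ have zero Lelong numbers. For $\psi,\psi'\in\cE^1$ we have $\MA(\max(\psi,\psi'))=\MA(\psi)$ on $\{\psi>\psi'\}$.

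\smallskip
(b) \emph{Smoothing}. Let $\psi_\delta(\xi)$ be the average of $\psi(\xi+\delta T\xi)$ against a smooth radial probability density on the unit ball of complex $3\times3$ matrices $T$. If $\psi$ is psh, so is $\psi_\delta$, and $\psi_\delta\downarrow\psi$. The map $\psi\mapsto\psi_\delta$ is continuous from $L^1$ to $C^0$. On $L^1$-bounded families of psh weights, for small $\delta$,
\[
\|\psi_\delta\|_{C^3}\le\delta^{-C},\qquad\|\psi_\delta-\psi\|_{L^1}\le C\delta,\qquad\|\psi_\delta\|_\infty\le C\log(1/\delta).
\]
The last bound follows from Skoda's integrability theorem and Jensen's inequality $e^{-a\psi_\delta}\le C\delta^{-4}\int e^{-a\psi}dV$. For $\psi\in\cE^1$ every $a>0$ is allowed, so that $\|\psi_\delta\|_\infty=o(\log(1/\delta))$.

\smallskip
(c) \emph{H\"ormander's estimate} \cite[Theorem 4.4.2]{Hor}. If $\Psi$ is psh on $\C^2$ and $f$ is a $\bar\partial$-closed $(0,1)$-form, then $\bar\partial F=f$ has a solution with
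\[
\int|F|^2e^{-2\Psi}(1+|\cdot|^2)^{-2}\le\int|f|^2e^{-2\Psi},
\]
provided the right-hand side is finite.

\smallskip
(d) \emph{Extension from a line} \cite{OT,Man}. Let $\Psi$ be $n-1$ times a psh weight, and let $L\subset\PP^2$ be a line. A form $q$ of degree $n-2$ on $L$ extends to $\PP^2$ with $\int|q|^2e^{-2\Psi}dV\le C\int_L|q|^2e^{-2\Psi}$, where $C$ is absolute. This is the adjoint extension theorem for the twist $\mathcal O(n)$ with weight $\Psi+\log\|\xi\|$.

\smallskip
(e) \emph{Determinantal representations} \cite{Dub,Vin,HV}. The image of $\cK_n$ under $(A,B)\mapsto p_{A,B}$ is the set $\cH_n$ of real forms of degree $n$, monic in $\lambda$, whose roots lie in $[-1,1]$ for every real unit vector $(x,y)$. This set has interior points. Suppose that $p\in\cH_n$ defines a smooth curve, of genus $g$. Then the bundle of eigenvectors identifies the unitary classes of pairs with $p_{A,B}=p$ with one connected real $g$-dimensional torus in the Picard variety.

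\smallskip
Singular curves form null sets in all integrals below, and we ignore them.

The slice of $\Lambda$ over $t$ has area $\pi|\im t|$. Hence $\tau$ is finite and has a density in $L^{1+c}(dV)$. If $\nu=f\tau$ has finite entropy, then
\begin{equation}\label{small}
\nu(Y)=o\bigl(1/\log(1/\eps)\bigr)\quad\text{uniformly for }V(Y)\le\eps,\text{ as }\eps\to0 .
\end{equation}
Indeed, $\tau(Y)\le C\eps^c$ and $\nu(Y)\le L\tau(Y)+(\log L)^{-1}\int_{f>L}f\log f\,d\tau$, and we take $L=\eps^{-c/2}$. By Skoda's theorem and Young's inequality, such a measure $\nu$ integrates all psh weights.

\section{Preparatory Results}\label{sec3}

\subsection{The Distribution of the Spectral Curve}
Let $p\in\cH_n$ define a smooth curve $X$. The projection $t$ is unramified over the real circle, and the preimage of that circle consists of $\ell=\lceil n/2\rceil$ ovals. They bound the connected surface $X_+:=X\cap\PP^2_+$. Its genus $h$ satisfies
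\[
g=\tbinom{n-1}2=2h+\ell-1,\qquad h=n^2/4+O(n).
\]
Let $\cQ$ be the $g$-dimensional space of real forms of degree $n-3$. For $q\in\cQ$ put
\[
r_q:=q/\partial_\lambda p,\qquad\omega_q:=r_q\,dt,\qquad\alpha_q:=\im\omega_q|_{X_+}.
\]
The $\omega_q$ are the real holomorphic differentials of $X$. By reflection, the $\alpha_q$ are the harmonic $1$-forms on $X_+$ that vanish along the boundary. Thus $q\mapsto\alpha_q$ identifies $\cQ$ with $H^1(X_+,\partial X_+;\R)$. Define
\[
\Per(p):=\Bigl|\det\Bigl(2\int_{\gamma_i}\alpha_{q_j}\Bigr)\Bigr|,
\]
where the $q_j$ are the monomials and the $\gamma_i$ form a basis of $H_1(X_+,\partial X_+;\mathbb Z)$. The cycles $\gamma_i-\bar\gamma_i$ form a basis of the anti-invariant cycles of $X$. So $\Per(p)$ is the covolume of the lattice of purely imaginary period vectors. By $dp$ and $dq$ we mean Lebesgue measure on the coefficients, and $\Delta$ is the modulus of the Vandermonde determinant.

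\begin{proposition}\label{prop2}
The image of Lebesgue measure on $\cK_n$ is the measure $c_n\Per(p)\,dp$ on $\cH_n$, where $c_n=(2\pi)^{(n-1)(n+2)/2}/\prod_{j<n}j!$.
\end{proposition}

\begin{proof}
By Weyl's integration formula we may take $B=\operatorname{diag}(b)$ with ordered $b$, distributed as $(2\pi)^{1-n}c_n\Delta(b)^2db$. Here $\Delta(b)\,db$ is Lebesgue measure on the terms of top degree of $p(\lambda,1,t)$.

Give the matrices $A$ the Poisson bracket $i\Tr A[\nabla f,\nabla f']$. Evaluation at $A=\operatorname{diag}(a)$ shows that $dA$ is the product of $\Delta(a)\,da$, which is Lebesgue measure on $p(\lambda,1,0)$, and the Liouville measure of the conjugacy class.

Let $\lambda_0$ be an eigenvalue of $A+t_0B$, with $t_0$ real, and let $P$ be its spectral projection. Up to the sign convention, the Hamiltonian flow of $\lambda_0$ is $\dot A=i[P,A]$. For $M=A+tB$ this reads
\[
\dot M=[N,M],\qquad N=-it_0P/(t-t_0).
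\]
Hence the flow preserves $p$. Normalize the eigenvector $e$ of $M$ by $l(e)=1$ with a generic linear form $l$, and let $(\lambda_j,t_j)$ be its poles on $X$. We have $\dot e=Ne-l(Ne)e$. The function $l(Ne)$ has residue $-it_0$ at $(\lambda_0,t_0)$, residue $-\dot t_j$ at $(\lambda_j,t_j)$, and no other poles. The residue theorem for $l(Ne)\omega_q$ gives
\[
\sum_jr_q(\lambda_j,t_j)\,\dot t_j=-it_0\,r_q(\lambda_0,t_0).
\]
The right-hand side is $i$ times the derivative of $\lambda_0$ in the direction $\delta p=tq$. The differentials of these eigenvalues span the differentials of all functions $f(p)$. So all such functions commute, and the flow of $f$ moves the eigenvector bundle with velocity $q\mapsto\pm i\,df(tq)$ in Abel coordinates.

As Hamiltonians take $A_{11},\dots,A_{n-1,n-1}$ and the $g$ coefficients of $\lambda^it^j$ with $j\ge1$ and $i+j\le n-2$. The first group generates the free action of the diagonal unitaries modulo scalars, with periods $2\pi$. The times of the second group are the Abel coordinates divided by $\pm i$. By (e), a level set has volume $(2\pi)^{n-1}\Per(p)$ in the time variables. Liouville measure is the product of the differentials of the Hamiltonians and of the times. Finally, the map from the $A_{jj}$ to the terms of degree $n-1$ of $p(\lambda,1,t)$ has Jacobian $\Delta(b)$, which cancels the remaining factor $\Delta(b)$.
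\end{proof}

Put $\sigma:=xy(x-y)$. We call the affine spaces $p+\sigma\cQ$ \emph{leaves}. A leaf is determined by the restrictions of $p$ to the three lines $\sigma=0$, that is, by the spectra $a,b,c$ of $A$, $B$, $A+B$. These restrictions have $3n-1$ free coefficients; let $dL$ be Lebesgue measure on them. Binary integer forms of any fixed degree $\ge2$ take arbitrary integer values at $(1,0)$, $(0,1)$, $(1,1)$. Therefore
\begin{equation}\label{leaf}
dp=dL\,dq,\qquad dL=\Delta(a)\Delta(b)\Delta(c)\,\delta\bigl(\textstyle\sum_i(a_i+b_i-c_i)\bigr)\,da\,db\,dc .
\end{equation}
Stirling's formula gives
\begin{equation}\label{stir}
\frac1{n^2}\log\frac{c_n2^g}{2^hh!}+\log n\longrightarrow1+\frac{\log(32\pi^2)}4 .
\end{equation}

\subsection{The Half Curve $X_+$}
On $\cQ$ we have a norm and an alternating form,
\[
\|q\|_p^2:=\int_{X_+}|r_q|^2d^2t,\qquad
\Omega(q,q'):=\int_{X_+}\alpha_q\wedge\alpha_{q'}=\int_{X_+}\im(r_q\bar r_{q'})\,d^2t .
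\]
The norms $\|\cdot\|_p$ define a Riemannian metric on each leaf, with volume element $d\vol$.

Let $f_1,\dots,f_{\ell-1}$ be the harmonic measures of all ovals but one. The form $\Omega$ is the intersection form. Its kernel in the integer cohomology has the basis $df_j$, and it is unimodular on the quotient. Let $\Capa(p)$ be the Gram determinant of the $df_j$. Let $\pm is_1,\dots,\pm is_h$, with $0<s_j\le1$, be the nonzero eigenvalues of $\Omega$ relative to $\|\cdot\|_p$. They are related to the Poincar\'e duality angles of DeTurck and Gluck (cf.\ \cite{Sho}).

By unimodularity, the integer cohomology has covolume $\Capa^{1/2}/\prod s_j$ for $\|\cdot\|_p$. Hence
\begin{equation}\label{per1}
\Per(p)\,dq=2^g\,\Capa(p)^{-1/2}\prod_js_j\;d\vol .
\end{equation}
By Stokes' theorem, the integral $I_j(q)$ of $\omega_q$ over the $j$th oval is $\pm\langle\alpha_q,df_j\rangle$. So \eqref{per1} can also be written as
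\begin{equation}\label{per2}
\Per(p)\,dq=\frac{2^g}{\Capa(p)\,h!}\,\bigl|I_1\wedge\dots\wedge I_{\ell-1}\wedge\Omega^h\bigr| .
\end{equation}

\begin{lemma}\label{cap}
Outside a subset of $\cK_n$ of volume at most $e^{-n^3}$, we have $\Capa(p_{A,B})\ge n^{-Cn}$.
\end{lemma}

\begin{proof}
The discriminant of $p_{A,B}$ in $\lambda$ is a binary form of degree $n(n-1)$. Its own discriminant $Q$ is a polynomial of degree at most $2n^4$, with integer coefficients, in the real and imaginary parts of the entries. It is not zero, because a generic curve has distinct simple branch values and $\cH_n$ has interior points.

A monic polynomial of degree $j$ has modulus at most $\eps$ on a real set of measure at most $4\eps^{1/j}$. Applying this to one variable at a time, we get $|Q|\ge e^{-n^{10}}$ outside a set of volume $e^{-n^3}$. The branch values then have mutual spherical distances at least $b:=e^{-n^C}$.

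Let $f=\sum a_jf_j$ have Dirichlet norm $1$, and write $df=\alpha_q$. We use the mean value inequality, in a local parameter when we are near a branch point. At spherical distance $r$ from the branch values it bounds the spherical density of $|\omega_q|$ by $C(r\max(r,b))^{-1/2}$.

Join the branch values in the upper hemisphere to the real circle by meridians. The preimage in $\overline{X_+}$ of these arcs and of the circle is connected, since its complement consists of discs. The integral of $|\omega_q|$ over it is at most $n^C\log(1/b)\le n^{C'}$. Thus $|a_j|\le n^{C'}$, and all eigenvalues of the Gram matrix are at least $n^{-C}$.
\end{proof}

\begin{lemma}\label{collar}
Write $t=\tan\phi$, and suppose that $X$ is unramified over $|\im\phi|<r$, where $r\le1$. Then
\[
\Capa(p)\le(C/r)^{\ell},\qquad\sum_j(s_j^{-2}-1)\le Cnr^{-3}.
\]
\end{lemma}

\begin{proof}
Each oval has a flat collar of width $r$ and circumference $\pi$ or $2\pi$. A linear test function gives $\|df_j\|^2\le C/r$, and the first bound follows from Hadamard's inequality.

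Let $\alpha$ be a unit vector in the plane belonging to $s_j$. It is orthogonal to all $df_i$. Hence $*\alpha=df$ on the half collars $0<\im\phi<r/2$, with $f$ of mean zero on each. Let $\chi$ be supported in the half collars, equal to $1$ near the boundary, with $|\nabla\chi|\le C/r$. Then $\beta:=*\alpha-d(\chi f)$ is closed and has compact support.

The harmonic representative $\alpha'$ of its relative class satisfies $\|\alpha'\|\le\|\beta\|$ and $\Omega(\alpha,\alpha')=\int\alpha\wedge*\alpha=1$. With the Poincar\'e inequality we obtain
\[
s_j^{-2}\le\|\beta\|^2\le1+Cr^{-2}\int_{0<\im\phi<r/2}|\alpha|^2 .
\]
Now sum over an orthonormal system. The half collars have total area at most $Cnr$. On them $\sum|\alpha|^2\le Cr^{-2}$, by the mean value inequality on $X$.
\end{proof}

\subsection{Curves through Random Points}
Consider the complex forms of degree $d$. They have dimension $N=\binom{d+2}2$, and a smooth weight $\psi$ gives them the squared norm $\int|q|^2e^{-2d\psi}dV$. For $Z=(\zeta_1,\dots,\zeta_k)\in(\PP^2_+)^k$ let $\nu_Z$ be the uniform measure on the $2k$ points $\zeta_i,\bar\zeta_i$. Let $D_\psi(Z)$ be the Gram determinant of the $2k$ functionals $q\mapsto q(\zeta)e^{-d\psi(\zeta)}$ at these points.

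\begin{lemma}\label{berg}
Let $\psi,\psi'$ be psh weights with $C^3$ norms at most $M$, where $2\le M\le d^{1/5}$. Then each of these functionals has norm at most $d^C$. If they are linearly independent, then
\begin{multline*}
\frac{\log D_\psi(Z)-\log D_{\psi'}(Z)}{2dN}=F_{\nu_Z}(\psi)-F_{\nu_Z}(\psi')\\
+O\Bigl(\bigl(1-\tfrac{2k}N\bigr)\|\psi-\psi'\|_\infty+M^Cd^{-1/5}\Bigr).
\end{multline*}
\end{lemma}

\begin{proof}
We use the local Morse inequality of \cite{Ber04}, keeping track of the error. Let $K(\zeta)$ be the squared norm of the functional at $\zeta$. In suitable local coordinates, $\psi$ is a pluriharmonic function plus $a_1|z_1|^2+a_2|z_2|^2+O(M|z|^3)$, with $a_j\ge0$. Apply the mean value inequality on the polydisc of radius $r=d^{-2/5}$, and note that $\int_{|z|<r}e^{-a|z|^2}d^2z\ge\pi/(a+r^{-2})$. This gives
\[
N^{-1}K\,dV\le\MA(\psi)+M^Cd^{-1/5}dV .
\]
Both $N^{-1}K\,dV$ and $\MA(\psi)$ have mass $1$, so they differ by $O(M^Cd^{-1/5})$ in total variation. Let $G_\psi$ be the Gram matrix of the norm in a fixed basis. Integrating the derivative of $\log\det G$ along the segment from $\psi'$ to $\psi$, we get
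\[
\log\det G_\psi-\log\det G_{\psi'}=-2dN\bigl(E(\psi)-E(\psi')+O(M^Cd^{-1/5})\bigr).
\]
Let $W$ be the common kernel of the functionals. Up to a factor independent of $\psi$,
\[
D_\psi(Z)=e^{-4dk\int\psi\,d\nu_Z}\,\det(G_\psi|_W)/\det G_\psi .
\]
Passing from $\psi$ to $\psi'$ changes $\log\det(G_\psi|_W)$ by at most $2d(N-2k)\|\psi-\psi'\|_\infty$. The formula follows.
\end{proof}

\begin{lemma}\label{seq}
Let $\psi$ be a smooth symmetric weight, let $a>0$, and let $0<e\beta\le\vartheta<1$. Let $\zeta_1,\dots,\zeta_k\in\PP^2_+$ be independent with law $\rho$. Outside an event of probability at most $(e\beta/\vartheta)^{\vartheta k}$, the following holds. If some real form $p$ of degree $d-1$ vanishes at all $\zeta_i$ and satisfies
\begin{equation}\label{full}
|p|\le e^{d\psi},\qquad\rho\bigl\{|p|\,|\im(x\bar y)|<e^{d(\psi-a)}\bigr\}\le\beta,
\end{equation}
then some subtuple $Z_1$ of at least $(1-\vartheta)k$ points has $D_\psi(Z_1)\ge e^{-4adk}$.
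\end{lemma}

\begin{proof}
Let $W_i$ be the space of forms of degree $d$ that vanish at $\zeta_j$ and $\bar\zeta_j$ for $j<i$. Let $B_i$ be the set of $\zeta$ for which the two functionals at $\zeta,\bar\zeta$, restricted to $W_i$, have Gram determinant less than $e^{-4ad}$. Call $i$ bad if $\rho(B_i)\le\beta$ and $\zeta_i\in B_i$. Given the earlier points, this has probability at most $\beta$. So there are at most $\vartheta k$ bad indices, outside an event of the stated probability.

Suppose that $p$ exists. Then $xp$ and $yp$ lie in every $W_i$ and have norm at most $1$. The Gram determinant at $\zeta$ is therefore at least $|p|^4|\im(x\bar y)|^2e^{-4d\psi}$. Hence $\rho(B_i)\le\beta$ for all $i$, and $\zeta_i\notin B_i$ unless $i$ is bad.

Delete the bad indices. Then $D_\psi(Z_1)$ is the product of the successive $2\times2$ Gram determinants. Deleting points only enlarges the spaces $W_i$, so each factor is at least $e^{-4ad}$.
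\end{proof}

From now on $\tau^k$ denotes the product measure restricted to $(\PP^2_+)^k$.

\begin{proposition}\label{prop3}
Let $u\in\cU$, let $\nu$ be a probability measure with $\Ent\nu<\infty$, and let $k=(1+o(1))n^2/4$. Suppose that $u\notin\cE^1$ or $\MA(u)\ne\nu$. Then for every $K$ there are neighborhoods $O$ of $u$ and $O'$ of $\nu$ such that, for large $n$,
\[
\tau^k\{Z:\ \nu_Z\in O',\text{ some }p\in\cH_n\text{ with }u_p\in O\text{ vanishes on }Z\}\le e^{-Kn^2}.
\]
\end{proposition}

\begin{proof}
Suppose that this fails for some $K$. Fix a small $\delta$. Choose $O$ so that $u'\le u_\delta+\delta$ and $\|u'-u_\delta\|_{L^1}\le C\delta$ for $u'\in O$.

We apply Lemma \ref{seq} with $d=n+1$, $\psi=u_\delta$, and $\rho$ the normalized restriction of $\tau$ to $\PP^2_+$. If $u_p\in O$ and $n$ is large, a constant multiple of $p$ satisfies \eqref{full} with $a=\sqrt\delta$ and $\beta=\delta^c$. Take $\vartheta=K'/\log(1/\delta)$, where $K'$ is large in terms of $K$ but independent of $\delta$. Then the exceptional event has $\tau^k$-measure less than $e^{-Kn^2}$.

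So for every $O'$ and infinitely many $n$ there is a tuple $Z$ with $\nu_Z\in O'$ that has a subtuple $Z_1$ as in Lemma \ref{seq}. For a smooth psh weight $\psi'$, Lemma \ref{berg} gives $\log D_{\psi'}(Z_1)\le o(n^3)$. We compare this with $D_{u_\delta}(Z_1)$ by the same lemma, let $n\to\infty$, and shrink $O'$. The result is
\[
F_\nu(\psi')\le F_\nu(u_\delta)+C\sqrt\delta+CK'\,\frac{\|\psi'\|_\infty+\|u_\delta\|_\infty}{\log(1/\delta)} .
\]
By (b) the last term is bounded, and $u$ is $\nu$-integrable. Hence $E(u_\delta)$ is bounded below, and $u\in\cE^1$. But then, again by (b), the last term tends to $0$ with $\delta$. Thus $u$ maximizes $F_\nu$, and $\MA(u)=\nu$ by (a). This contradicts the hypothesis.
\end{proof}

\section{First Part of the Proof of Theorem \ref{thm2}}\label{sec4}

In this section we prove the upper bound. Let $O$ be a neighborhood of $u\in\cU$. Let $\mathcal Z(O)$ be the set of $Z\in(\PP^2_+)^h$ on which some $p\in\cH_n$ with $u_p\in O$ vanishes.

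Expanding the wedge product in \eqref{per2} gives
\begin{equation}\label{expand}
|I_1\wedge\dots\wedge I_{\ell-1}\wedge\Omega^h|\le\int\Bigl|\bigwedge_{j=1}^{\ell-1}r(\zeta'_j)\wedge\bigwedge_{i=1}^h\bigl(\re r(\zeta_i)\wedge\im r(\zeta_i)\bigr)\Bigr|\prod_jdt'_j\prod_id^2t_i .
\end{equation}
Here $r(\zeta)$ is the functional $q\mapsto r_q(\zeta)$. The points $\zeta_i=(\lambda_i,t_i)$ run over $X_+$, and the points $\zeta'_j=(\lambda'_j,t'_j)$ run over the ovals.

We integrate \eqref{expand} over the part of a leaf where $p\in\cH_n$ and $u_p\in O$. For fixed $t_i$ and $t_j'$, take the $\lambda_i$ and $\lambda'_j$ as new variables. These are $g$ real variables. The variation $\delta p=\sigma q$ moves a root by $-\sigma r_q$. So the Jacobian is the integrand of \eqref{expand} times $\prod|\sigma(t_i)|^2\prod|\sigma(t'_j)|$. Where the Jacobian is not zero, the points determine $p$ in its leaf, because passing through them is a nonsingular linear system. The integral is therefore at most
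\[
\tau^h(\mathcal Z(O))\Bigl(\int\frac{d\lambda'\,dt'}{|t'(1-t')|}\Bigr)^{\ell-1},
\]
where $(\lambda',t')$ runs over the real points of all curves of $\cH_n$ in the leaf.

By Weyl's inequality, $\lambda'$ is within $|t'|$ of the spectrum of $A$, within $|1-t'|$ of that of $A+B$, and within $1$ of that of $t'B$. These spectra are fixed on the leaf. Hence the last integral is at most $Cn$.

We combine this with Proposition \ref{prop2}, \eqref{leaf}, \eqref{per2} and Lemma \ref{cap}:
\begin{equation}\label{upper}
\Vol\{u_{A,B}\in O\}\le e^{-n^3}+n^{Cn}\,\frac{c_n2^g}{h!}\,\tau^h(\mathcal Z(O))\sup_{u_p\in O}\Delta(a)\Delta(b)\Delta(c).
\end{equation}
We now take $\limsup n^{-2}\log$ of the factors and let $O$ shrink to $u$. By truncation of the logarithm, the supremum contributes at most the first term of \eqref{S}.

It remains to treat $\tau^h(\mathcal Z(O))$. Let $\nu$ be a conjugation invariant probability measure on $\Lambda$. By Sanov's theorem,
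\[
\inf_{O'\ni\nu}\limsup_{n\to\infty}\frac1h\log\tau^h\{\nu_Z\in O'\}\le-\Ent\nu-\log2 .
\]
The term $\log2$ appears because the points themselves are distributed according to $2\nu|_{\PP^2_+}$. Together with Proposition \ref{prop3}, this shows that every $\nu$ other than $\MA(u)$ has a neighborhood that contributes at most $e^{-Kn^2}$, for any given $K$ and small $O$. If $u\notin\cE^1$, this holds for every $\nu$.

The space of these measures is compact, so finitely many neighborhoods cover it. Thus the factor $\tau^h(\mathcal Z(O))$ contributes at most $-\frac14(\Ent\MA(u)+\log2)$ if $u\in\cE^1$, and $-\infty$ otherwise. From \eqref{upper} and \eqref{stir} we conclude that
\begin{equation}\label{UB}
\inf_O\limsup_{n\to\infty}S_n(O)\le S(u).
\end{equation}

\section{The Proof of the Lower Bound}\label{sec5}

Throughout this section $u\in\cU$ is fixed with $S(u)>-\infty$, and $\nu:=\MA(u)$. We first construct a form that stays in $\cH_n$ under perturbations which are small near the real plane. We then correct it so that it passes through $(1-o(1/\log n))n^2/4$ random points. In each of the remaining $o(n^2/\log n)$ dimensions we can afford to lose a power of $n$.

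\subsection{Parameters and Coordinates}
We use parameters
\[
\eps\gg\kappa\gg\eta\gg\delta\gg\delta_1\gg\delta_2,\qquad\eps=n^{-c_0}.
\]
Each is a fixed, sufficiently high power of its predecessor. The exponent $c_0>0$ is chosen last, so small that $\delta_2^{-C}\le n^{1/10}$ for all the absolute exponents $C$ that occur. Put
\[
m:=4\lceil\eps n/4\rceil,\qquad m':=\lceil\eta n\rceil,\qquad d:=n-m,\qquad d':=d-m' .
\]

We work on the double cover of $\PP^2$ given by
\[
\xi(z,w)=\bigl(z+w,\ 1+zw,\ i(1-zw)\bigr),
\]
and write $U=u\circ\xi$ and $U_\delta=u_\delta\circ\xi$. Points of $\PP^2$ at distance $r$ have preimages at distance at most $C\sqrt r$. Forms of degree $n$ become symmetric polynomials of degree at most $n$ in each variable. Such a polynomial $f$ comes from a real form if $f(z,w)=(zw)^n\overline{f(1/\bar z,1/\bar w)}$, and from a monic form if $z^0w^n$ has coefficient $1$.

The set $\PP^2_+$ corresponds to $|zw|<1$. The line $\lambda=ax+by$ becomes $z+w=\gamma+\bar\gamma zw$ with $\gamma=a+ib$. For $|\gamma|\le1$ it does not meet $\{|z|<1<|w|\}$. Therefore $\nu|_{\PP^2_+}$ is carried by the image of the unit bidisc $\D^2$. Also, the psh function
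\[
U_0(z,v):=u\bigl(1+zv,\ z+v,\ i(v-z)\bigr)=U(z,1/v)+\log|v|
\]
is pluriharmonic on $\D^2$. It satisfies $U_0(0,0)=0$ and $U_0(\bar v,\bar z)=U_0(z,v)$. Moreover $U_0\le W+C$, where $W:=\log^+|z|+\log^+|v|$.

Let $dP(\theta)=d\theta/(2\eta\cosh(\pi\theta/2\eta))$. This is harmonic measure at $0$ on either side of the strip $|\re s|<\eta$, normalized to mass $1$. Define
\begin{align*}
U^\pm(z,w)&:=\int U(e^{\mp\eta-i\theta}z,\ e^{\pm\eta+i\theta}w)\,dP(\theta),\\
\Phi(z,v)&:=\int U_0(e^{-\eta-i\theta}z,\ e^{-\eta-i\theta}v)\,dP(\theta)=U^+(z,1/v)+\log|v|-\eta .
\end{align*}
Then $U^-(z,w)=U^+(w,z)$. Subharmonicity in the strip gives
\begin{equation}\label{strip}
U\le\tfrac12(U^++U^-).
\end{equation}
On $e^\eta\D^2$ we have $\Phi=\re H$, where $H$ is holomorphic, $H(0,0)=0$, and $H(\bar v,\bar z)=\overline{H(z,v)}$. By the Borel--Carath\'eodory inequality, $H$ and its first two derivatives are bounded by $\eta^{-C}$ on $e^{2\eta/3}\D^2$. Let $\cN_r$ be the set where $\log|z|$ and $\log|w|$ lie in $[-r,r]$. On $\cN_{3\delta}$ put
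\[
e_+(z,w):=w^ne^{d'H(z,1/w)},\qquad e_-(z,w):=e_+(w,z).
\]

The functions $U^\pm$ agree on the unit torus, and their gradients are at most $\eta^{-C}$ on $\cN_{\eta/2}$. So \eqref{strip} gives $U_\delta\le U^++\eta^{-C}\sqrt\delta$ on $\cN_{3\delta}$. Since $U^+\le C$ there, it follows that
\begin{equation}\label{dom}
e^{dU_\delta}\le e^{\kappa n}|e_+|\quad\text{on }\cN_{3\delta}.
\end{equation}

Let $G$ be the set of points $(z,w)$ at which
\begin{equation}\label{G}
|z|,|w|\le e^{-\eps},\qquad U\ge-1/\eps,\qquad U>U_\delta-\eta,\qquad\sup\nolimits_{1/n}U^\pm\le U+\kappa .
\end{equation}
The supremum is taken over the polydisc of radius $1/n$ about the point. We identify $G$ with its image in $\PP^2_+$.

Psh functions that are bounded in $L^1_{\rm loc}$ have gradients bounded in $L^1_{\rm loc}$. Hence $\|U^\pm-U\|\le C\eta$ in $L^1(\D^2)$. Harnack's inequality at radius $n^{-1/2}$ gives $\|\sup_{1/n}U^\pm-U^\pm\|\le Cn^{-1/2}$ in the same norm. By Chebyshev's inequality, the part of the image of $\D^2$ outside $G$ has volume at most $C\eps$. Thus \eqref{small} yields
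\begin{equation}\label{nuG}
2\nu(G)=1-o(1/\log n).
\end{equation}

Finally, for a monic form $p$ of degree $n$ with $|p|\le C^n$ on $\PP^2$, put
\[
p^*(\xi):=\max_{\xi'}|p(\xi')|\exp\bigl(-n^6\operatorname{dist}(\xi,\xi')\bigr),
\]
extended homogeneously of degree $n$. The maximum of $|p|$ on a ball of radius $n^{-6}$ is at least $n^{-Cn}$ times its global maximum. So $p^*\ge n^{-Cn}$, and the maximum defining $p^*(\xi)$ is attained within distance $n^{-4}$ of $\xi$. Since $\log p^*$ is $n^6$-Lipschitz, the mean value inequality gives
\begin{equation}\label{mean}
|q|\le n^Cp^*\int\frac{|q|}{p^*}\,dV\quad\text{on }\PP^2
\end{equation}
for all forms $q$ of degree at most $n$.

\subsection{A Family of Hyperbolic Forms}
The next two lemmas are modelled on the Bernstein--Szeg\H o polynomials of one variable.

\begin{lemma}\label{model}
There is a real monic form $p_0$ of degree $n$ with $|p_0|\le C^n$ such that
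\begin{align}
|p_0-e_+-e_-|&\le e^{-\eta^2n/20}(|e_+|+|e_-|)&&\text{on }\cN_{3\delta},\label{m1}\\
p_0^*&\le\exp(dU-\eps m+3\kappa n)&&\text{on }G.\label{m2}
\end{align}
\end{lemma}

\begin{proof}
Let $\chi(z,v)$ be a cutoff that equals $1$ on $e^{\eta/3}\D^2$ and is supported in $e^{2\eta/3}\D^2$. Use (c) with $\Psi=d'\Phi+(m'-3)W$ to solve $\bar\partial F_1=e^{d'H}\bar\partial\chi$. Since $W\ge\eta/3$ on the support of $\bar\partial\chi$,
\[
\int|F_1|^2e^{-2\Psi}(1+|z|^2+|v|^2)^{-2}\le C\eta^{-2}e^{-2(m'-3)\eta/3}.
\]
The function $F:=\chi e^{d'H}-F_1$ is entire, and the corresponding integral for $F$ is bounded. So $F$ is a polynomial of degree at most $d$ in each variable, with coefficients at most $C^n$.

On $e^{\eta/10}\D^2$ we have $W\le\eta/5$. The mean value inequality at radius $n^{-2}$ therefore gives $|F-e^{d'H}|\le e^{-\eta^2n/10}|e^{d'H}|$ there. We average $F$ with $\overline{F(\bar v,\bar z)}$ and divide by the value at the origin. This preserves the estimates up to constant factors. Put
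\[
p_0:=w^nF(z,1/w)+z^nF(w,1/z).
\]
This polynomial is symmetric, real and monic, and it satisfies \eqref{m1}.

In the variables $(z,w)$ the integral bound for $F$ implies
\[
\int_{\D^2}|w^dF(z,1/w)|^2e^{-2d'U^+}\le C .
\]
Consider points within distance $Cn^{-2}$ of a point of $G$. By \eqref{G} and the mean value inequality, both terms of $p_0$ are at most $n^Ce^{-\eps m}e^{d'(U+\kappa)}$ there, with $U$ evaluated at the point of $G$. Since $d'U\le dU+m'/\eps$, we get \eqref{m2}.
\end{proof}

\begin{lemma}\label{hyp}
Let $p$ be a real monic form of degree $n$ with
\begin{equation}\label{close}
|p-e_+-e_-|\le n^{-1}(|e_+|+|e_-|)\quad\text{on }\cN_\delta .
\end{equation}
Then $p\in\cH_n$, and its curve is unramified over $|\im\phi|<\delta^2$, where $t=\tan\phi$. For fixed real $(x,y)\ne0$, the roots $a_j$ of $p(\cdot,x,y)$ have mutual distances at least $n^{-C}$, and
\begin{equation}\label{vdm}
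\log\Delta(a)\ge\tfrac12n^2\,\Sigma(\mu_{x,y})-Cn\log n .
\end{equation}
\end{lemma}

\begin{proof}
Put $z=e^{i(\phi-\alpha)}$ and $w=e^{i(\phi+\alpha)}$. Then $\xi=2e^{i\phi}(\cos\alpha,\cos\phi,\sin\phi)$, and $e_+/e_-=e^{2i\Theta}$ with
\[
\Theta=n\alpha+\frac{d'}{2i}\bigl(H(z,1/w)-H(w,1/z)\bigr).
\]
The function $\Theta-n\alpha$ is odd and $2\pi$-periodic in $\alpha$.

For real $\phi$ let $\mu=\mu_{\cos\phi,\sin\phi}$ and $\hat\mu_j=\int\cos(j\arccos s)\,d\mu(s)$. For $|s|<1$ we have $U_0(e^{i\phi}s,e^{-i\phi}s)=-2\re\sum_{j\ge1}\hat\mu_js^j/j$. Hence, for real $\alpha$,
\begin{equation}\label{phase}
\partial_\alpha\Theta=(n-d')+d'\Bigl(1+2\sum_{j\ge1}\gamma_j\hat\mu_j\cos j\alpha\Bigr),\qquad\gamma_j=e^{-j\eta}\!\int\cos j\theta\,dP(\theta).
\end{equation}
The expression in parentheses is the density of a convolution of positive measures on the circle. So $\partial_\alpha\Theta\ge\eps n$.

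The first two derivatives of $\Theta$ in $(\alpha,\phi)$ are at most $n\eta^{-C}$. Let $|\im\phi|<\delta^2$. It follows that $\Theta$ is univalent on $|\im\alpha|<\delta/2$, and that its image contains all the discs $|\Theta-(j-\frac12)\pi|\le1$. On the boundaries of these discs, $|e_++e_-|\ge c(|e_+|+|e_-|)$. By Rouch\'e's theorem each disc contains exactly one zero of $p$.

The discs with $1\le j\le n$ give $n$ distinct roots $\lambda=\cos\alpha$. For real $\phi$ the corresponding $\alpha$ are real, by symmetry. So $p\in\cH_n$. The separation of the roots follows from the upper bound on $\partial_\alpha\Theta$.

Let $\mu'$ be the image of the probability measure $d\Theta/(\pi n)$ on $[0,\pi]$ under $\alpha\mapsto\cos\alpha$. For measures on $[-1,1]$ we have $\Sigma(\mu)=-\log2-2\sum_j\hat\mu_j^2/j$. Since $|\gamma_j|\le1$, equation \eqref{phase} gives $\Sigma(\mu')\ge\Sigma(\mu)$.

The roots $a_j$ lie in consecutive intervals $J_j$ of $\mu'$-measure $1/n$. For $s\in J_i$, $s'\in J_j$ and $1<i<j<n$ we have $|s-s'|\le|a_{i-1}-a_{j+1}|$. We sum the logarithms and use the separation for the $O(n)$ pairs of roots that do not appear. This gives $n^2\Sigma(\mu')\le2\log\Delta(a)+Cn\log n$. So \eqref{vdm} holds for unit vectors, and the general case follows by scaling.
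\end{proof}

\begin{lemma}\label{leaves}
There is a set of leaves of $dL$-measure at least
\[
\exp\bigl(\tfrac12n^2(\Sigma(\mu_{1,0})+\Sigma(\mu_{0,1})+\Sigma(\mu_{1,1}))-Cn\log n\bigr),
\]
each of which contains a form $p_1$ with $|p_1-p_0|\le n^{-2}p_0^*$.
\end{lemma}

\begin{proof}
Fix one of the three lines $\sigma=0$, and let $a_1>\dots>a_n$ be the roots of $p_0$ on it. Consider on this line the $n-1$ polynomials $p_0/((\lambda-a_j)(\lambda-a_{j+1}))$. The determinant of their coefficients has modulus $\Delta(a)/\prod|a_j-a_{j+1}|\ge C^{-n}\Delta(a)$.

Put $\Psi=(1-\frac1n)\log|p_0|$. By the separation of the roots, these polynomials have $L^2(e^{-2\Psi})$ norms at most $n^C$ on the line. Extend them by (d) and take real parts. By \eqref{mean} and $p_0^*\ge n^{-Cn}$, the extensions are bounded by $n^Cp_0^*$. Multiply them by the equations of the other two lines.

Doing this for each line gives $3n-3$ real forms of degree $n$. We add $x\partial_\lambda p_0$ and $y\partial_\lambda p_0$, which are bounded by $n^Cp_0^*$ by Cauchy's estimate. The restrictions of these $3n-1$ forms to $\sigma=0$ have a block triangular coefficient matrix. Its determinant has modulus at least $C^{-n}\Delta(a)\Delta(b)\Delta(c)$. Now add to $p_0$ all their linear combinations with coefficients at most $n^{-C'}$, and use \eqref{vdm}.
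\end{proof}

\subsection{Interpolation at Random Points}

\begin{proposition}\label{prop4}
There are integers $k=(1-o(1/\log n))n^2/4$, with $k\le h$, and sets $\cY_n\subset G^k$ with the following properties.

(i) $\tau^k(\cY_n)\ge\exp\bigl(-k(\Ent\nu+\log2)-o(n^2)\bigr)$.

(ii) $\nu_Y\to\nu$ uniformly for $Y\in\cY_n$.

(iii) Let $Y\in\cY_n$, and prescribe complex values of modulus at most $e^{du_\delta}$ at its points. Then some real form $q$ of degree $d$ takes these values and satisfies $|q|\le e^{2\kappa n}e^{du_\delta}$ everywhere.
\end{proposition}

\begin{proof}
\emph{Step 1: an auxiliary measure.} Put $\hat u:=\max(u,u_\delta-\eta)$. Then $|\hat u-u_\delta|\le\eta$, and $\MA(\hat u)=\nu$ on $G\cup\bar G$ by (a). Let $\nu'$ be the sum of $\nu|_{G\cup\bar G}$ and the rest of $\MA(\hat u)$, the latter smoothed at scale $\delta_2$ by the averaging in (b). Put $\rho:=2\nu'|_{\PP^2_+}$. This is a probability measure.

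Let $\varphi$ be a symmetric psh weight with $\sup\varphi=0$. Integration by parts gives
\[
\Bigl|\int(\varphi_{\delta_1}-\varphi)\bigl(\MA(\hat u)-\MA(u_\delta)\bigr)\Bigr|\le4\|\hat u-u_\delta\|_\infty\le4\eta .
\]
Also $\int(\varphi_{\delta_1}-\varphi)\MA(u_\delta)\le\delta^{-C}\delta_1$. Passing from $\MA(\hat u)$ to $\nu'$ does not decrease the integral of $\varphi$, and it changes that of $\varphi_{\delta_1}$ by at most $\delta_1^{-C}\delta_2$. Hence
\begin{equation}\label{approx}
\int(\varphi_{\delta_1}-\varphi)\,d\rho\le C\eta .
\end{equation}
The weights $\varphi_{\delta_1}$ are bounded by $\delta_1^{-C}$ in $C^1$. So we can choose among them an $\eta$-net for the supremum norm with at most $\exp(\delta_1^{-C'})$ elements.

\emph{Step 2: a large determinant.} Let $k_0$ be the largest integer with $2k_0<\binom{d+1}2$. Let $Z$ consist of $k_0$ independent points with law $\rho$. By counting dimensions, some real form $p$ of degree $d-1$ with $\max|p|=1$ vanishes on $Z$.

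Put $\varphi=u_p$, and let $\psi$ be an element of the net within $\eta$ of $\varphi_{\delta_1}$. By \eqref{approx}, the form $n^{-C}e^{-\eta d}p$ satisfies \eqref{full} with $a=3\sqrt\eta$ and $\beta=C\sqrt\eta$. Here we use that $|\im(x\bar y)|\ge c\eps$ on $G$, and that the rest of $\rho$ has density at most $\delta_2^{-C}$.

We apply Lemma \ref{seq} with $\vartheta=\eta^{1/4}$, and Hoeffding's inequality, to all elements of the net at once. With probability tending to $1$ we obtain a subtuple $Z_1$ of at least $(1-\eta^{1/4})k_0$ points with $\log D_\psi(Z_1)\ge-C\sqrt\eta\,n^3$. Moreover, the integrals of $\psi$ and $u_\delta$ against $\nu_{Z_1}$ are within $C\eta^{1/4}\log n$ of those against $\MA(\hat u)$.

The weight $\hat u$ maximizes $F_{\MA(\hat u)}$ and is within $\eta$ of $u_\delta$. Therefore
\[
F_{\nu_{Z_1}}(u_\delta)\ge F_{\nu_{Z_1}}(\psi)-C\eta^{1/4}\log n,
\]
and Lemma \ref{berg} gives
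\begin{equation}\label{bigdet}
\log D_{u_\delta}(Z_1)\ge-\eta^{1/5}n^3 .
\end{equation}

\emph{Step 3: a well conditioned subtuple.} Choose a subtuple $Z_2$ of $Z_1$ that maximizes $D_{u_\delta}(Z_2)e^{\kappa n|Z_2|}$. All these determinants are at most $n^{Cn^2}$. So \eqref{bigdet} shows that at most $C\eta^{1/5}n^2/\kappa\le\eps n^2$ points are deleted.

Compare $Z_2$ with the tuples obtained by deleting one more point. This shows that the $2\times2$ Schur complement of each pair $\zeta,\bar\zeta$ in the Gram matrix has determinant at least $e^{-\kappa n}$. Its norm is at most $n^C$. The inverses of these Schur complements are the diagonal blocks of the inverse Gram matrix, which therefore has trace at most $n^Ce^{\kappa n}$.

Prescribe conjugate values at conjugate points, and take the interpolant of least norm. It is real, and by Lemma \ref{berg} it satisfies the bound in (iii). So (iii) holds for $Z_2$ and for all its subtuples.

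\emph{Step 4: the measure.} We regard $\rho$ as a mixture, and keep only the points of $Z_2$ that were drawn from the part $2\nu|_G$. By \eqref{nuG}, with probability tending to $1$ at least $k$ points remain, for a deterministic $k$ as in the statement. We keep exactly $k$ of them, and call this tuple $Y$.

Put $f=2\,d\nu/d\tau$. Then $\log f$ is $\nu$-integrable, and only $o(n^2)$ points have been deleted. By the law of large numbers, in probability,
\begin{equation}\label{lln}
\nu_Y\to\nu,\qquad\frac1k\sum_{\zeta\in Y}\log f(\zeta)\to\Ent\nu+\log2 .
\end{equation}
Let $\cY_n$ be the set of tuples in $G^k$ that satisfy (iii), and satisfy \eqref{lln} with errors that tend to $0$ sufficiently slowly. There are $\binom{k_0}k=e^{o(n^2)}$ choices for the positions of $Y$ in $Z$. So $\cY_n$ has measure at least $e^{-o(n^2)}$ for the product of the measures $f\tau$. The second relation in \eqref{lln} turns this into (i).
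\end{proof}

\subsection{Conclusion of the Lower Bound}
Let $O$ be an open neighborhood of $u$. By the uniqueness in (a), Proposition \ref{prop3} applies to $\nu$ and to every potential in the compact set $\cU\setminus O$. We may therefore remove from $\cY_n$ all tuples on which some $p\in\cH_n$ with $u_p\notin O$ vanishes, without affecting property (i).

\emph{Curves through $Y$.} Fix a leaf and a form $p_1$ from Lemma \ref{leaves}. Let $\mathcal A$ be the set of $p$ in this leaf that satisfy \eqref{close} and $u_p\in O$. The real form
\[
\Gamma:=i\,2^{-m}\bigl((x-iy)^m-(x+iy)^m\bigr)
\]
is divisible by $\sigma$, since $4$ divides $m$. We have $|\Gamma\circ\xi|=|1-(zw)^m|$. This is at least $\frac12$ on $G$, and at most $e^{\kappa n}$ on $\cN_{3\delta}$.

Let $Y\in\cY_n$. By \eqref{m2} and Proposition \ref{prop4}(iii), there is a real form $q$ of degree $d$ that equals $p_1/\Gamma$ on $Y$ and satisfies
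\[
|q|\le e^{-\eps m+6\kappa n}e^{du_\delta}.
\]
Since $\kappa\ll\eps^2$, estimate \eqref{dom} gives $|\Gamma q|\le e^{-\eps m/2}|e_+|$ on $\cN_{3\delta}$. The form $p_2:=p_1-\Gamma q$ lies in the leaf, vanishes on $Y$, and is bounded by $C^n$. On $\cN_{2\delta}$ it satisfies \eqref{close} with $Cn^{-2}$ in place of $n^{-1}$.

Let $\cQ_Y$ be the space of forms in $\cQ$ that vanish on $Y$. By Proposition \ref{prop4}(iii) it has dimension $g-2k=o(n^2/\log n)$. Put
\[
\mathcal B:=\{q\in\cQ_Y:\ |\sigma q|\le n^{-2}p_2^*\}.
\]
Every $p\in p_2+\sigma\mathcal B$ satisfies \eqref{close}, so it lies in $\cH_n$ by Lemma \ref{hyp}. It vanishes on $Y$, so it lies in $\mathcal A$.

\emph{The volume of this family.} For such $p$ and for $q\in\cQ$, partial fractions give
\[
\frac qp=\sum_j\frac{r_q(\lambda_j,t)}{\lambda-\lambda_j},
\]
where the $\lambda_j$ are the roots over $t$. We integrate this over $|t|\le1$, and likewise in the chart $y=1$. By the Cauchy--Schwarz inequality, $\int|q/p|\,dV\le C\sqrt n\,\|q\|_p$. Since $|p|\le2p_2^*$, estimate \eqref{mean} shows that $\mathcal B$ contains the $\|\cdot\|_p$-ball of radius $n^{-C}$ in $\cQ_Y$. This holds for every $p$ in the family. So the Riemannian volume of $p_2+\sigma\mathcal B$ is at least
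\begin{equation}\label{fibre}
n^{-C(g-2k)}=e^{-o(n^2)}.
\end{equation}

\emph{Integration over $Y$.} For $p\in\mathcal A$ and $Y=(\zeta_i)\in X_+^k$, consider the $2k$ functionals $\re r(\zeta_i)$, $\im r(\zeta_i)$ on $(\cQ,\|\cdot\|_p)$. Let $J(p,Y)$ be the square root of their Gram determinant. For fixed $t_i$, the map from $p$ to the roots $(\lambda_i)$ has normal Jacobian $J\prod|\sigma(t_i)|^2$. The coarea formula and \eqref{fibre} give
\begin{equation}\label{coarea}
\int_{\mathcal A}\Bigl(\int_{X_+^k}J(p,Y)\prod_id^2t_i\Bigr)d\vol(p)\ge e^{-o(n^2)}\tau^k(\cY_n).
\end{equation}

Let $K(\zeta,\zeta')=\sum r_q(\zeta)\overline{r_q(\zeta')}$, summed over an orthonormal basis of $\cQ$. The Gram determinant of the complex functionals $r(\zeta_i)$, $r(\bar\zeta_i)$ is $4^kJ^2$. So Fischer's inequality gives $J\le2^{-k}\det K(\zeta_i,\zeta_j)$. The nonzero eigenvalues of the kernel $K/2$ on $X_+$ are the numbers $(1\pm s_j)/2$, and $1/2$ with multiplicity $\ell-1$. The inner integral in \eqref{coarea} is thus at most $k!$ times their $k$th elementary symmetric function. For every $b>0$ this is at most
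\[
k!\;b^{-k}(1+b)^{h+\ell}\exp\Bigl(b\sum_j(1-s_j)\Bigr).
\]

By Lemmas \ref{collar} and \ref{hyp}, uniformly on $\mathcal A$,
\begin{equation}\label{sj}
\sum_j(s_j^{-2}-1)=o(n^2),\qquad\Capa(p)\le e^{o(n^2)}.
\end{equation}
Since $h-k=o(n^2)$, we may let $b\to\infty$ slowly and bound the inner integral by $k!\,e^{o(n^2)}$. From \eqref{coarea}, \eqref{per1}, \eqref{sj} and Proposition \ref{prop4}(i) we now obtain
\[
\int_{\mathcal A}\Per(p)\,dq\ge e^{-o(n^2)}\,2^g\vol(\mathcal A)\ge\frac{2^g}{2^hh!}\exp\bigl(-h\Ent\nu-o(n^2)\bigr).
\]
We integrate over the leaves of Lemma \ref{leaves}, and use Proposition \ref{prop2} and \eqref{stir}. This proves
\begin{equation}\label{LB}
\liminf_{n\to\infty}S_n(O)\ge S(u).
\end{equation}

\section{Summing up the Proofs of Theorems \ref{thm1} and \ref{thm2}}\label{sec6}

Theorem \ref{thm2} follows from \eqref{UB} and \eqref{LB}, the lower bound being trivial when $S(u)=-\infty$. The theorem implies that $S$ is upper semicontinuous. Since $\cU$ is compact, it gives the large deviation bounds for all open and closed sets. The functions $u\mapsto\int V_j\,d\mu_{x_j,y_j}$ are continuous. So Varadhan's lemma proves Theorem \ref{thm1}(i), with the value \eqref{var}.

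We turn to Theorem \ref{thm1}(ii). The GUE pair has density
\[
(n/2\pi)^{n^2}\exp\bigl(-\tfrac n2\Tr(A^2+B^2)\bigr).
\]
Let $\mathcal I$ be the lower semicontinuous envelope of \eqref{rate}. The lower bound with rate $\mathcal I$ follows from Theorem \ref{thm2}, applied for every $R$. For every $K$ there is a $K'$ such that $\Tr(A^2+B^2)\le K'n$ outside an event of probability $e^{-Kn^2}$. This gives exponential tightness, so it suffices to prove the upper bound for a compact set $\mathcal F$.

Let $f$ be the odd function with $f(a)=a$ on $[0,R]$ and $f(R+s)=R+s/(1+s)$ for $s\ge0$. For the eigenvalues $a_i$ of $A$ put $s_i=(|a_i|-R)_+$. The Jacobian of $A\mapsto f(A)$ is the product of the $n^2$ divided differences of $f$ at the pairs $(a_i,a_j)$. It is at least $\prod_i(1+s_i)^{-4n}$. Also
\[
\frac{a_i^2-f(a_i)^2}2\ge\frac{Rs_i^2}{1+s_i}\ge4\log(1+s_i)-\frac CR
\]
for large $R$. Hence the density of $(f(A),f(B))$ is at most $e^{Cn^2/R}$ times the GUE density. This pair satisfies the cutoff with radius $2R+2$.

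If $\Tr(A^2+B^2)\le K'n$, then $f(A)-A$ and $f(B)-B$ have rank at most $K'n/R^2$. The eigenvalue distributions therefore move by at most $2K'/R^2$ in the L\'evy metric. Let $\mathcal F_R$ be the corresponding closed neighborhood of $\mathcal F$. By Theorem \ref{thm2}, the upper exponential rate of the probability of $\mathcal F$ is at most $\max(-K,\ C/R-\inf_{\mathcal F_R}\mathcal I)$. We let $R\to\infty$ and then $K\to\infty$. This completes the proof of Theorem \ref{thm1}.

\section{Proof of Proposition \ref{prop1}}\label{sec7}

For non-real $t$ write $\lambda=a+bt$ with real $a,b$, and put
\[
s=1+|t|^2,\qquad\varrho=\frac{s\,|at-b|^2}{4(\im t)^2}.
\]
The ellipse \eqref{ell} is the set $\varrho\le1$. It has foci $\pm2\sqrt{1+t^2}$ and area $4\pi(\im t)^2/s$, and $a^2+b^2\le4$ on it. The classical formula for the potential of an ellipse gives
\[
u=\tfrac12\log s+\tfrac14(a^2+b^2)-\tfrac12\quad\text{for }\varrho\le1 .
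\]
For $\varrho\ge1$ it gives $u=\re\bigl(\log\zeta+(1+t^2)/2\zeta^2\bigr)$, where $\zeta$ is the larger root of $\zeta^2-\lambda\zeta+1+t^2$. This expression is pluriharmonic.

The two expressions agree to first order on $\varrho=1$. Inside, the Levi form is positive, with determinant $(1-\varrho)/(16s(\im t)^2)$. So $u$ extends to a continuous weight that is psh off the real plane. The real plane is removable for continuous psh functions, and hence $u\in\cU(2)\cap\cE^1$. For non-real $t$,
\[
\MA(u)=\frac{(1-\varrho)_+}{2\pi^2s(\im t)^2}\,d^2\lambda\,d^2t .
\]
This measure has mass $1$, so it is all of $\MA(u)$.

Under this measure $t$ is uniformly distributed on the Riemann sphere, and $\varrho$ has density $2(1-\varrho)$ on $[0,1]$. The means of
\[
\log(1-\varrho),\qquad\log|t(1-t)|^2,\qquad\log s,\qquad\log(\im t)^2
\]
are $-\frac12$, $\log2$, $1$ and $-2\log2$, respectively. Therefore
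\[
\Ent\MA(u)=2\log2-\tfrac32-2\log\pi .
\]
The measures $\mu_{1,0}$, $\mu_{0,1}$, $\mu_{1,1}$ are semicircle laws with variances $1$, $1$, $2$. A semicircle law of variance $v$ has $\Sigma=\frac12\log v-\frac14$. Inserting these values into \eqref{S} gives $S(u)=1+\log2\pi$, as claimed.

\end{document}
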